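# Planar solitary waves in multidimensional FPUT lattices are stable in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that near-sonic planar solitary waves of Fermi–Pasta–Ulam–Tsingou (FPUT) lattices on $\mathbb Z^d$ are nonlinearly stable for all time, and asymptotically stable near the front. The result holds in every dimension, for scalar or vector displacements, and for rational or irrational directions of propagation. The perturbation need only have small energy. For supersonic waves of any amplitude, we prove that a spectral condition implies the same conclusion.

## 1. Introduction

### 1.1 The problem and previous results

Let $\mathcal B=-\mathcal B\subset\mathbb Z^d\setminus\{0\}$ be a finite set containing $e_1,\dots,e_d$. Write $D_bf(x)=f(x+b)-f(x)$, $D_j=D_{e_j}$ and $\nabla=(D_1,\dots,D_d)$. We study
$$\ddot q=\sum_{b\in\mathcal B}V_b'(D_bq),\qquad q:\mathbb Z^d\times\mathbb R\to\mathbb R^m. \tag{1}$$
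The potentials are smooth and satisfy $V_{-b}(r)=V_b(-r)$, $V_b(0)=0$, $V_b'(0)=0$ and $K_b:=V_b''(0)>0$.

For nearest-neighbour chains ($d=1$), Friesecke and Pego [FP] proved stability of near-sonic solitary waves, and Mizumachi [M1] extended this to the energy space. Toda solitons and high-energy waves were treated in [MP] and [HM].

For $d=2$ the following is known.

- Planar solitary waves exist: see Friesecke–Matthies [FM] and, for general directions, Chen–Herrmann [CH]. The latter explicitly leave stability aside.
- The KP-II approximation controls modulated waves of amplitude $h^2$ for times $O(h^{-3})$ (Hristov–Pelinovsky [HP], Pelinovsky–Schneider [PS]).
- *Linear* stability was proved for the semi-discrete 2D Toda equation by Mizumachi [M3]. For two-dimensional FPU lattices it is the subject of the recent preprint [L]. I have not had access to the text of [L]. I use nothing from it and claim no priority for linear stability when $d=2$.

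Nonlinear stability of line solitary waves in the whole plane is known for KP-II [M2]. Mizumachi and Shimabukuro [MS] proved it for the Benney–Luke equation under polynomially localized perturbations. To my knowledge there is no all-time nonlinear result for (1) with $d\ge2$. Even for dissipative lattices, the spectral approach of [HHV] requires a rational direction.

### 1.2 Results

Write $k_b=k\cdot b$. A planar wave $q=Q_k(t-k\cdot x)$ with slowness $k\in\mathbb R^d$ satisfies
$$Q_k''=\sum_bV_b'(R_b^k),\qquad R_b^k(s)=Q_k(s-k_b)-Q_k(s). \tag{2}$$
Let $\gamma(k)$ be the largest eigenvalue of $\Gamma(k)=\frac12\sum_bk_b^2K_b$. The wave is supersonic if $\gamma(k)<1$. Fix $\kappa\ne0$ and $a>0$.

**(W)** We have $\gamma(\kappa)<1$. For $k$ near $\kappa$, (2) has nonconstant solutions, smooth in $(k,s)$, with $Q_k(-\infty)=0$. The function $Q_k'$ and each of its $(k,s)$-derivatives is $O(e^{-4a|s|})$, uniformly in $k$. The profiles are translated so that $\int\partial_kQ_k'\cdot Q_k''\,ds=0$ at $k=\kappa$.

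We drop the index $k$ when $k=\kappa$. Put $H^j_\alpha=e^{\alpha s}H^j(\mathbb R)$ and $L^2_\alpha=H^0_\alpha$. On perturbations $e^{\zeta\cdot x}w(t-\kappa\cdot x)$ with $\zeta\in\mathbb C^d$, the linearization of (1) acts as
$$L(\zeta)w=w''-\sum_bV_b''(R_b)\big(e^{\zeta\cdot b}w(\cdot-\kappa_b)-w\big).$$

Suppose $\mathsf T(\zeta)$ is an analytic operator family, real for real $\zeta$, and $\mathsf T(0)$ is Fredholm of index zero with one-dimensional kernel. Lyapunov–Schmidt reduction gives a scalar analytic function $\mathcal D$ with real Taylor coefficients such that $|\mathcal D(\zeta)|\asymp\|\mathsf T(\zeta)^{-1}\|^{-1}$ near $0$. We call it the *dispersion function*. By Riemann's extension theorem it is unique up to a nonvanishing real-analytic factor.

We call $\mathcal D$ *dissipative* if $\mathcal D(\zeta)=A(\zeta,\zeta)+B(\zeta)+O(|\zeta|^4)$, with $A$ symmetric bilinear and $B$ cubic, and for all real $\theta\neq0$,
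$$\mathcal E(\theta):=A(\kappa,\theta)^2-\tfrac12A(\kappa,\kappa)A(\theta,\theta)>0,\qquad A(\theta,\theta)=0\ \Rightarrow\ A(\kappa,\theta)B(\theta)<0. \tag{3}$$
This says that long modulations of the front obey a damped wave equation. The condition is unaffected by the nonvanishing factor or by real linear changes of coordinates.

**(S)** For $\sigma\ge0$ and $\theta\in[-\pi,\pi]^d$, not both zero, $L(\sigma\kappa+i\theta):H^1_{a_\sigma}\to H^{-1}_{a_\sigma}$ is invertible, where $a_\sigma=\max(a,\sigma+a/2)$. The operator $L(0):H^1_a\to H^{-1}_a$ is Fredholm of index zero with kernel $\mathbb CQ'$, and the dispersion function is dissipative.

**Theorem 1.** *Assume (W) and (S), and let $q^0=Q(t-\kappa\cdot x)$. There are $\epsilon_0,C>0$ with the following property. Suppose*
$$(q,\dot q)|_{t=0}=(q^0,\dot q^0)|_{t=0}+(u_0,u_1),\qquad \epsilon^2:=\sum_x\Big(|u_1|^2+\sum_b|D_bu_0|^2\Big)\le\epsilon_0^2 .$$
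*Then the solution of (1) exists for all $t\geq0$. There is an arrival time $T:\mathbb Z^d\to\mathbb R$ such that, with $k(x)=\nabla T(x)$ and*
$$E(x,t)=\big|\dot q-Q'_{k(x)}(t-T(x))\big|^2+\sum_b\big|D_bq-R_b^{k(x)}(t-T(x))\big|^2,$$
*we have*
$$\sup_{t\ge0}\sum_xE(x,t)+\int_0^\infty\sum_xe^{-2a|t-T(x)|}E(x,t)\,dt\le C\epsilon^2, \tag{4}$$
$$\sum_x|\nabla^2T|^2+\sup_{r\in\mathbb R}\sum_{r\le\kappa\cdot x\le r+1}|\nabla T-\kappa|^2\le C\epsilon^2. \tag{5}$$
*The time integrand in (4) tends to $0$ as $t\to\infty$. If $d\ge2$, then $\nabla T(x)\to\kappa$ as $|x|\to\infty$, so the front recovers its original speed and direction.*

**Theorem 2.** *Let $\gamma(\kappa^0)=1$ be a simple eigenvalue of $\Gamma(\kappa^0)$, with unit eigenvector $\mathbf n$. Suppose*
$$g:=\sum_b(\kappa^0_b)^3\,V_b'''(0)[\mathbf n,\mathbf n,\mathbf n]\ne0 .$$
*Then for every $\vartheta<1$ sufficiently close to $1$, (W) and (S) hold at $\kappa=\vartheta\kappa^0$ for some $a>0$. Thus Theorem 1 applies to these waves.*

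For example, take the scalar square lattice of [PS], with potential $r^2/2-r^3/3$. Theorem 2 covers every direction except $\pm(1,-1)$. In those two directions (2) is linear and there are no solitary waves.

The assumption $K_b>0$ includes the vector model of [HP] and networks of convex central-force springs under tension. It excludes unstressed central-force springs. We do not verify (S) at large amplitude.

### 1.3 Method

The key idea comes from [MS], which builds on [M1, M2, PW]. One subtracts the *free* solution with data $(u_0,u_1)$. A virial estimate shows that the supersonic front outruns it. The remainder lies in an exponentially weighted space, where the only slow modes are damped modulation waves. The linear forcing of these modes by the free solution is then written as a derivative.

The implementation in [MS] uses continuous translations in space and decay rates for localized data. Neither is available here, so we make two changes.

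- We modulate the arrival time at each site. In the variables $(x,s)$, the linearization commutes with $\mathbb Z^d$ for every direction.
- We replace decay rates by a frequency-space inequality (Lemma 3). The dangerous cubic term is a discrete divergence, because the modulation equation derives from an averaged Lagrangian in Whitham's sense.

In Sections 2–4, constants depend only on the lattice and the wave family.

## 2. Linear theory

**Lemma 3.** *Let $\mathcal D$ be dissipative, and define $X\in\mathbb R^d$ by $X\cdot\zeta=A(\kappa,\zeta)$. There are $c,K>0$ such that, for small $\zeta=\sigma\kappa+i\theta$ with $\sigma\ge0$,*
$$\operatorname{Re}\big(\overline{X\cdot\zeta}\,\mathcal D(\zeta)\big)+K|\mathcal D(\zeta)|^2\ge c|\zeta|^4. \tag{6}$$
*Any real-analytic function that vanishes to second order at $0$, and is close enough to $\mathcal D$ on a fixed complex ball, is also dissipative. It satisfies (6), with its own $X$, on a fixed neighbourhood.*

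*Proof.* Direct expansion gives
$$\operatorname{Re}\big(\overline{X\cdot\zeta}\,A(\zeta,\zeta)\big)=2\sigma\big(\mathcal E(\theta)+\mathcal E(\sigma\kappa)\big)\gtrsim\sigma|\zeta|^2.$$
The remaining terms on the left of (6) equal
$$-A(\kappa,\theta)B(\theta)+KA(\theta,\theta)^2+O_K(\sigma|\zeta|^3+|\zeta|^5).$$
By (3) and compactness of the sphere, the first two of these sum to at least $c|\theta|^4$ for large $K$. This proves (6). All these inequalities persist under the stated perturbations, by Cauchy's estimates. ∎

For functions $v(x,s)$, with $s=t-\kappa\cdot x$, the linearized operator is
$$\mathcal Lv=v''-\sum_bV_b''(R_b)\big(v(x+b,s-\kappa_b)-v(x,s)\big).$$
Let $\ell^2_\sigma$ have norm $\|f\|_\sigma^2=\sum_xe^{-2\sigma\kappa\cdot x}\|f(x)\|^2$. Unknowns take values in $H^1_a$ and sources in $H^{-1}_a$.

**Lemma 4.** *For $0<\sigma\le a/2$, the map $\mathcal L:\ell^2_\sigma H^1_a\to\ell^2_\sigma H^{-1}_a$ is invertible. The inverses agree on intersections. If $f$ is supported in $t\ge0$, so is $\mathcal L^{-1}f$.*

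*Proof.* By (S), compactness of the torus and Plancherel's theorem, $\mathcal L:\ell^2_\sigma H^1_{a_\sigma}\to\ell^2_\sigma H^{-1}_{a_\sigma}$ is invertible for all $\sigma>0$. The weight is $e^{-\sigma\kappa\cdot x-as}$ for $\sigma\le a/2$, and $e^{-\sigma t-as/2}$ for $\sigma\ge a/2$.

In each range, the conjugated operator extends analytically in $\sigma$. Changing $\operatorname{Im}\sigma$ only conjugates it by a unimodular function. So for smooth compactly supported $f$, the solution is analytic in $\sigma$ and independent of $\operatorname{Im}\sigma$. It is therefore independent of $\sigma$. Density gives the second assertion.

For large $\sigma$, the equation gives $a_\sigma^2\|v\|\le\|f\|+C\|v\|$ in $L^2$ with weight $e^{-\sigma t-as/2}$. Here $C$ is independent of $\sigma$, because the differences in $\mathcal L$ are taken at fixed $t$. If $f$ is a test function supported in $t>0$, letting $\sigma\to\infty$ gives $v=0$ for $t<0$. Translation, mollification and truncation give the general case. ∎

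Let $H_\perp=\{w\in H^1_a:\int w'\cdot Q''=0\}$. By the normalization in (W), every $v$ can be written uniquely as
$$v=w-\phi\,Q'+p\cdot\partial_kQ,\qquad w(x)\in H_\perp,\quad p=\nabla\phi,$$
with $\phi$ scalar. Moreover $\|v\|_\sigma\asymp\|(\phi,w)\|_\sigma$. For a fixed $k$, define
$$\Xi_b^k=D_bw+D_bp\cdot\partial_kQ_k-(D_b\phi-b\cdot p)Q_k',$$
$$\rho_b^k=(w+\Xi_b^k)(x,s-k_b)-w(x,s),\qquad \mathbb L_k(\phi,w)=w''-\sum_bV_b''(R_b^k)\rho_b^k .$$
Differentiating (2) in $s$ and $k$ gives $L(0)Q'=0$ and $L(0)\partial_{k_j}Q=-\sum_bb_jV_b''(R_b)Q'(\cdot-\kappa_b)$. Hence
$$\mathcal Lv=\mathbb L_\kappa(\phi,w). \tag{7}$$

Let $\mathbf Z(x)$ be the array of values of $\nabla^2\phi$ and $w$ within a fixed distance of $x$, and let $Z(x)$ be its norm. This distance depends only on $\mathcal B$ and may be enlarged finitely many times. Write $\langle f_1,f_2\rangle=\int f_1\cdot f_2\,ds$, and define the action
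$$\mathcal S(k)=\int\Big(\tfrac12|Q_k'|^2-\tfrac12\sum_bV_b(R_b^k)\Big)ds .$$
Subscripts on $\mathcal S$ denote derivatives, and repeated indices $i,j$ are summed.

**Lemma 5.** *There are bounded linear functionals $\lambda_j^k$, Lipschitz in $k$, such that*
$$\langle Q_k',\mathbb L_k(\phi,w)\rangle=-\mathcal S_{ij}(k)D_ip_j+\lambda_j^k(D_j\mathbf Z). \tag{8}$$

*Proof.* Suppress $k$, and let $J_b(f)=\int Q'(s)\cdot V_b''(R_b(s))f(s-k_b)\,ds$. Since $R_{-b}(s-k_b)=-R_b(s)$,
$$J_{-b}(f)=\int Q'(s-k_b)\cdot V_b''(R_b(s))f(s)\,ds. \tag{9}$$
So $J_b(Q')=J_{-b}(Q')$. By (9) and the $s$-derivative of (2), the terms not involving $\Xi_b$ cancel on the left of (8). What remains is $-\sum_bJ_b(\Xi_b)$.

Modulo translates of third differences of $\phi$,
$$D_bp_j=b_iD_ip_j,\qquad D_b\phi-b\cdot p=\tfrac12(b_ib_j-\delta_{ij}b_i)D_ip_j .$$
These third differences, and $D_bw$, contribute to the last term of (8). The term $\delta_{ij}b_i$ cancels between $b$ and $-b$. It therefore suffices to show
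$$\mathcal S_{ij}=\sum_b\Big(b_iJ_b(\partial_{k_j}Q)-\tfrac12b_ib_jJ_b(Q')\Big). \tag{10}$$

By (2), the variation of $Q$ does not contribute to $\mathcal S_i$. Using also $\int V_b'(R_b)\cdot R_b'=0$, we get $\mathcal S_i=\frac12\sum_bb_i\int V_b'(R_b)\cdot Q'$. Differentiate again, integrate the term containing $\partial_{k_j}Q'$ by parts, and use (9). This gives
$$\mathcal S_{ij}=\tfrac12\sum_bb_i\big(J_b(\partial_{k_j}Q)-J_{-b}(\partial_{k_j}Q)-b_jJ_b(Q')\big),$$
which is (10). ∎

We also need a discrete Noether identity. For a smooth function $\Sigma(p)$, put $\mathcal T_i=(X\cdot p)\Sigma_i-X_i\Sigma$. Since $D_ip_j$ is symmetric in $i,j$, Taylor's formula gives
$$(X\cdot p)\,\Sigma_{ij}(p)D_ip_j=D_i[\mathcal T_i(p)]+O\big(\sup|\mathcal T''|\,|\nabla p|^2\big). \tag{11}$$
The supremum is over a ball containing the values of $p$ involved.

Set
$$N^2=\sum_xZ(x)^2,\qquad P^2=\sup_r\sum_{r\le\kappa\cdot x\le r+1}|p(x)|^2 .$$

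**Proposition 6.** *Let $f\in\ell^2_{a/2}H^{-1}_a$ be real and vanish for $\kappa\cdot x>n$. Let $\mathbb L_\kappa(\phi,w)=f$ be solved by Lemma 4, and put $f_0=\langle Q',f\rangle$. Then $N$ and $P$ are finite and, uniformly in $n$,*
$$N^2+P^2\lesssim\|f\|_0^2+\sup_\omega\Big|\sum_x\omega(\kappa\cdot x)(X\cdot p)f_0\Big|, \tag{12}$$
*where $\omega$ ranges over nonincreasing functions $\mathbb R\to[0,1]$, and $X=-\mathcal S''(\kappa)\kappa$.*

*Proof.* The right side is finite, because $p$ and $f$ are square summable on $\{\kappa\cdot x\le n\}$.

*Bound for $N$.* Let $\hat f(\zeta)=\sum_x e^{-\zeta\cdot x}f(x)$, where $\zeta=\sigma\kappa+i\theta$ and $0<\sigma\le a/2$. Then $\hat v=\hat w+\hat\phi\,q_\zeta$, where $q_\zeta=-Q'+(e^{\zeta_j}-1)\partial_{k_j}Q$. By (7), $L(\zeta)q_\zeta=O(|\zeta|^2)$.

The range of $L(0)$ has codimension one and annihilates $Q'$. Fix a real $\psi$ with $\langle Q',\psi\rangle=1$. For small $\zeta$, the map $(w,c)\mapsto L(\zeta)w+c\psi$ is uniformly invertible from $H_\perp\times\mathbb C$ to $H^{-1}_a$. So we can solve
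$$L(\zeta)(q_\zeta+w_\zeta)=\mathcal D(\zeta)\psi,\qquad w_\zeta\in H_\perp,\quad \|w_\zeta\|+|\mathcal D(\zeta)|=O(|\zeta|^2). \tag{13}$$
This is the Lyapunov–Schmidt reduction. Pairing with $Q'$ and using (8) shows that $A=-\mathcal S''(\kappa)$.

The equation becomes $L(\zeta)(\hat w-\hat\phi w_\zeta)+\mathcal D\hat\phi\,\psi=\hat f$. Consequently
$$\|\hat w-\hat\phi w_\zeta\|+|\mathcal D\hat\phi|\lesssim\|\hat f\|,\qquad \hat f_0=\mathcal D\hat\phi+O(|\zeta|\|\hat f\|),$$
and so
$$\overline{X\cdot\hat p}\,\hat f_0=\overline{X\cdot\zeta}\,\mathcal D|\hat\phi|^2+O(|\zeta|^2|\hat\phi|\|\hat f\|).$$
Lemma 3 and Young's inequality give, for small $\zeta$,
$$|\zeta|^4|\hat\phi|^2+\|\hat w\|^2\le C_1\operatorname{Re}\big(\overline{X\cdot\hat p}\,\hat f_0\big)+C_2\|\hat f\|^2 .$$
Away from $\zeta=0$, (S) bounds $L(\zeta)^{-1}$ uniformly down to $\sigma=0$. So the inequality holds there too, after increasing $C_2$. Integrate in $\theta$ and let $\sigma\downarrow0$. Fatou's lemma and dominated convergence bound $N^2$ as in (12), with $\omega=1$.

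*Bound for $P$.* Take $\omega(y)=(1+e^{\mu(y-r)})^{-1}$ with $\mu>0$ small and fixed. Multiply (8) at $k=\kappa$ by $\omega(\kappa\cdot x)X\cdot p$ and sum. The sums converge since $p\in\ell^2_{\mu/2}$.

Apply (11) with $\Sigma=\frac12A(p,p)$, for which $\kappa\cdot\mathcal T=\mathcal E(p)$. Summation by parts gives
$$\sum|\omega'|\big(\mathcal E(p)-C\mu|p|^2\big)\le\Big|\sum\omega(X\cdot p)f_0\Big|+CN^2+C\sum|\omega'||p|Z .$$
Since $\mathcal E$ is positive definite, this bounds $\sum|\omega'||p|^2$ uniformly in $r$. ∎

## 3. Construction of the modulated wave

We will fix a small $\delta>0$ and then take $\epsilon\ll\delta$. Implicit constants are independent of both.

### 3.1 The free solution

Let $u$ solve (1) for $t\ge0$ with data $(u_0,u_1)$, and set $u=0$ for $t<0$. Put $u_b=D_bu$ and $\mathfrak e=\frac12|\dot u|^2+\frac12\sum_bV_b(u_b)$. Conservation of energy shows that $u$ is global, that $\mathfrak e\asymp|\dot u|^2+\sum_b|u_b|^2$, and that $\sum_x\mathfrak e\lesssim\epsilon^2$.

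**Lemma 7.** *If $|D_jT-\kappa\cdot e_j|\le\delta$ on $\mathbb Z^d$ for all $j$, then $\sum_x\int_0^\infty e^{-2a|t-T(x)|}\mathfrak e\,dt\lesssim\epsilon^2$.*

*Proof.* Let $\psi=\tanh\nu(t-T(x))$, with $0<\nu\le a$. Equation (1) gives
$$\frac d{dt}\sum_x\psi\mathfrak e=\sum_x\Big(\dot\psi\,\mathfrak e-\frac12\sum_bD_b\psi\;V_b'(u_b)\cdot\dot u\Big).$$
Here $D_b\psi=-(\kappa_b+O(\delta+\nu))\dot\psi$. By Cauchy–Schwarz,
$$\Big|\frac12\sum_b\kappa_bK_bu_b\cdot\dot u\Big|\le\gamma(\kappa)^{1/2}\Big(\frac12|\dot u|^2+\frac14\sum_bK_bu_b\cdot u_b\Big).$$
Since $\gamma(\kappa)<1$, the derivative is at least $c\sum\dot\psi\,\mathfrak e$ for a small fixed $\nu$. Integrate in time. ∎

### 3.2 A truncated system

We look for $q-u$ in the form
$$\tilde q(x,t)=Q_{k(x)}(s)+w(x,s),\qquad s=t-T(x),\quad T=\kappa\cdot x+\phi,\quad k(x)=\kappa+p(x).$$
Then $D_b\tilde q=R_b^{k(x)}+\rho_b$, where
$$\rho_b=\big(Q_{k(x+b)}+w(x+b)\big)(s-D_bT)-Q_{k(x)}(s-k(x)\cdot b)-w(x,s).$$
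This depends only on the array $\mathbf Y(x)$ of values of $p$ and $w$ within a fixed distance of $x$. Where these values are small, Taylor's formula gives
$$\|\rho_b\|_{L^2_a}\lesssim Z,\qquad\|\rho_b-\rho_b^{k(x)}\|_{L^2_a}\lesssim Z^2. \tag{14}$$

Define
$$\mathcal N_b(R,\rho,u)=V_b'(R+\rho+u)-V_b'(R)-V_b'(u)-V_b''(R)\rho .$$
For bounded $R$ and $|\rho|,|u|\le\delta$,
$$\begin{gathered}|\partial_R\mathcal N_b|+|\partial_\rho\mathcal N_b|\lesssim\delta,\qquad|\partial_u\mathcal N_b|\lesssim|R|+|\rho|,\qquad|\mathcal N_b|\lesssim\delta|\rho|+|R||u|,\\ \mathcal N_b=(V_b''(R)-K_b)u+O(|\rho|^2+|u|^2).\end{gathered} \tag{15}$$

Let $\pi$ denote radial retraction onto the ball of radius $\delta$ in a Hilbert space. Consider, with $k=k(x)$,
$$w''-\sum_bV_b''(R_b^k)\rho_b=\sum_b\mathcal N_b\big(R_b^k,\pi\rho_b,u_b(x,T(x)+s)\big). \tag{16}$$
Without $\pi$, this is the equation satisfied by $q-u$. It can be written $\mathbb L_\kappa(\phi,w)=F$, where
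$$F_x(\phi(x),\mathbf Y(x))=\sum_b\Big(V_b''(R_b^k)\rho_b-V_b''(R_b^\kappa)\rho_b^\kappa+\mathcal N_b(R_b^k,\pi\rho_b,u_b)\Big).$$

On $|\mathbf Y|\le\delta$, the map $F_x$ is $C\delta$-Lipschitz into $H^{-1}_a$. We check the two variables separately.

- *Dependence on $\mathbf Y$.* The first two terms cancel to first order. Bounded translations are Lipschitz in the shift as maps $H^1_a\to L^2_a$. The third term is handled by (15).
- *Dependence on $\phi(x)$.* Changing $\phi(x)$ by $\xi$ changes $u_b$ by $O(\epsilon|\xi|)$, except on an interval of length $|\xi|$, where the change is $O(\epsilon)$. The function $e^{-as}(|R_b^k|+|\rho_b|)$ is bounded in $L^2\cap L^\infty$. So $e^{-as}\mathcal N_b$ changes by $O(\epsilon|\xi|)$ in $L^2+L^1\subset H^{-1}$.

Put $\tilde F(x)=F_x(\phi(x),\pi\mathbf Y(x))$ and $\|\cdot\|_*=\|\cdot\|_{a/4}+\|\cdot\|_{a/2}$. For $\sigma\in\{a/4,a/2\}$, (15) gives
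$$\|\tilde F(0,0)\|_\sigma^2\lesssim\int_0^\infty e^{-2\sigma t}\sum_x\mathfrak e\,dt\lesssim\epsilon^2.$$
By Lemma 4 and contraction, for each $n\in\{0,1,\dots,\infty\}$ the equation
$$\mathbb L_\kappa(\phi_n,w_n)=\mathbf 1_{\kappa\cdot x\le n}\,\tilde F(\phi_n,w_n)$$
has a unique solution of finite $\|\cdot\|_*$ norm. It satisfies
$$\|(\phi_n,w_n)\|_*\lesssim\epsilon. \tag{17}$$
For both values of $\sigma$, contraction also gives
$$\|(\phi_{n'},w_{n'})-(\phi_n,w_n)\|_\sigma\lesssim\big\|(\mathbf 1_{\kappa\cdot x\le n'}-\mathbf 1_{\kappa\cdot x\le n})\tilde F(\phi_n,w_n)\big\|_\sigma. \tag{18}$$

### 3.3 The uniform estimate

Fix $M\ge2$ so that $M/2$ exceeds $|\kappa|$ times the radii of all local expressions below.

**Proposition 8.** *Let $n<\infty$. Suppose $(\phi,w)=(\phi_n,w_n)$ satisfies $|\mathbf Y(x)|\le\delta$ for $\kappa\cdot x\le n+M$. Then, uniformly in $n$,*
$$N+P+\|\mathbf 1_{\kappa\cdot x\le n+1}\tilde F\|_0\lesssim\epsilon .$$

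*Proof.* **Step 1: size of the source.** Any two points of the half-space $\{\kappa\cdot x\le n+M\}$ are joined inside it by a shortest lattice path: take the steps that decrease $\kappa\cdot x$ first. So $\phi$ is $\delta$-Lipschitz there in the $\ell^1$ metric, and it has a $\delta$-Lipschitz extension to $\mathbb Z^d$.

Let $U(x)^2$ be the sum of $\int_0^\infty e^{-2a|t-T(y)|}\mathfrak e(y,t)\,dt$ over $y$ within a fixed distance of $x$. Lemma 7, (14) and (15) give
$$\sum_{\kappa\cdot x\le n+M/2}U^2\lesssim\epsilon^2,\qquad\|\tilde F(x)\|\lesssim\delta Z+U\quad(\kappa\cdot x\le n+1). \tag{19}$$
By (17) and the Lipschitz bound, $|T(x)|\ge\frac12|\kappa\cdot x|-1$ on the half-space. Boundary terms at $t=0$ will therefore be bounded by
$$U_0(x):=e^{-2a|\kappa\cdot x|}\mathfrak e(x,0)^{1/2}.$$

**Step 2: divergence structure.** Let $\Sigma(p)$ be $\mathcal S(\kappa+p)$ minus its second-order Taylor polynomial. We claim that for $\kappa\cdot x\le n$,
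$$f_0=\Sigma_{ij}(p)D_ip_j+\sum_bD_bG_b+H,\qquad|G_b|\lesssim\delta Z+U,\quad|H|\lesssim Z^2+U^2+U_0. \tag{20}$$

Equation (16) holds at these sites. With $k=k(x)$, (14) and (15) turn it into
$$\langle Q_k',\mathbb L_k(\phi,w)\rangle=\int_0^\infty Q_k'\cdot\sum_b(V_b''(R_b^k)-K_b)u_b\,dt+O(Z^2+U^2), \tag{21}$$
where the profiles are evaluated at $t-T(x)$. By Lemma 5 and the discrete product rule,
$$f_0-\langle Q_k',\mathbb L_k(\phi,w)\rangle=\Sigma_{ij}(p)D_ip_j+D_j\big[(\lambda_j^\kappa-\lambda_j^{k(x)})\mathbf Z\big]+O(Z^2).$$

It remains to treat the integral in (21). Substitute $\sum_bK_bu_b=\ddot u+O(\mathfrak e)$, integrate by parts, and use (2). The integral becomes $\sum_bI_b(x)+O(U^2+U_0)$, where
$$I_b(x)=\int_0^\infty\big(Q_k'\cdot V_b''(R_b^k)u_b+V_b'(R_b^k)\cdot\dot u\big)dt=O(U).$$

In $I_{-b}(x+b)$, the two profiles equal $Q_k'(s-k_b)$ and $-R_b^k(s)$ up to $O(Ze^{-4a|s|})$. Also $u_{-b}(x+b)=-u_b(x)$. Hence
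$$I_b(x)+I_{-b}(x+b)=-\int_0^\infty\frac d{dt}\big(V_b'(R_b^k)\cdot u_b\big)dt+O(ZU)=O(U_0+ZU).$$
Thus $\sum_bI_b=-\frac12\sum_bD_bI_{-b}+O(U_0+ZU)$, which proves (20).

**Step 3: summation.** Let $\chi=\omega(\kappa\cdot x)\mathbf 1_{\kappa\cdot x\le n}$, with $\omega$ as in (12). This is a monotone function of $\kappa\cdot x$ with values in $[0,1]$, so $\sum|D_b\chi||p|^2\lesssim P^2$. Multiply (20) by $\chi X\cdot p$ and sum.

- For the first term, use (11), where now $\mathcal T=O(|p|^3)$ and $\mathcal T''=O(\delta)$. Summation by parts gives $O(\delta P^2+\delta N^2)$.
- For the second term, summation by parts and (19) give $O((\delta N+\epsilon)(N+P))$.
- The last term gives $O(\delta N^2+\epsilon^2+\epsilon P)$, since $|p|\le\delta$ and $\sum|p|U_0\lesssim\epsilon P$.

Proposition 6 and (19) now yield
$$N^2+P^2\lesssim\delta(N^2+P^2)+\epsilon(N+P)+\epsilon^2 .$$
Since $N$ and $P$ are finite, $N+P\lesssim\epsilon$. The bound for $\tilde F$ follows from (19). ∎

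The hypothesis of Proposition 8 holds for $n=0$, by (17). Suppose it holds for $n$. Then $|\mathbf Y_n|\lesssim\epsilon$ everywhere, and (18) gives
$$\|(\phi_{n+1},w_{n+1})-(\phi_n,w_n)\|_{a/4}\lesssim\epsilon e^{-an/4}.$$
So $|\mathbf Y_{n+1}|\le C\epsilon\le\delta$ on $\{\kappa\cdot x\le n+1+M\}$, with $C$ independent of $n$. By induction, the hypothesis holds for all $n$.

By (18) and dominated convergence, $(\phi_n,w_n)\to(\phi,w):=(\phi_\infty,w_\infty)$. By Fatou's lemma and (17), the limit satisfies
$$N+P+\|(\phi,w)\|_*\lesssim\epsilon,\qquad|\phi(x)|\lesssim\epsilon\big(1+(\kappa\cdot x)_+\big). \tag{22}$$
In particular, (5) holds, and (16) holds at every site.

## 4. Proof of Theorem 1

It remains to identify $\tilde q$ with $q-u$ and to bound the energy. Write $\bar R_b=R_b^{k(x)}(t-T(x))$. Equation (16) says that
$$\ddot{\tilde q}=\sum_b\Phi_b(x,t,D_b\tilde q), \tag{23}$$
$$\Phi_b(x,t,r)=V_b'(\bar R_b)+V_b''(\bar R_b)(r-\bar R_b)+\mathcal N_b(\bar R_b,\pi(r-\bar R_b),u_b).$$
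The functions $\Phi_b$ are uniformly Lipschitz in $r$. They equal $V_b'(r+u_b)-V_b'(u_b)$ when $|r-\bar R_b|\le\delta$.

**Initial data.** For $t\le0$ we have $|t-\kappa\cdot x|\ge(\kappa\cdot x)_+$, so (22) gives $|\bar R_b-D_bq^0|\lesssim\epsilon$. Thus $q^0$ also solves (23) for $t<0$. The difference $y=\tilde q-q^0$ therefore satisfies
$$|\mathcal Ly|\lesssim\delta\sum_b|D_by|\qquad(t<0),$$
with differences taken at fixed $t$.

In the variable $t-\kappa\cdot x$,
$$\|y(x)\|_{H^1_a}\lesssim e^{a|\phi(x)|}\big(|\phi(x)|+|p(x)|+\|w(x)\|\big).$$
By (22), $e^{a|\phi|}\lesssim1+e^{a\kappa\cdot x/4}$, so $y\in\ell^2_{a/2}H^1_a$. Lemma 4 shows that $y=\mathcal L^{-1}(\mathbf 1_{t<0}\mathcal Ly)$ for $t<0$. Hence
$$\|\mathbf 1_{t<0}y\|\lesssim\delta\|\mathbf 1_{t<0}y\|\qquad\text{in }\ell^2_{a/2}L^2_a .$$
Therefore $\tilde q=q^0$ for $t\le0$. By (23), $\tilde q$ is $C^1$ in time, so it has the same data as $q-u$.

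**Identification.** The solution $q$ exists locally, since $(\dot q-\dot q^0,D_bq-D_bq^0)$ solves a locally Lipschitz ODE in $\ell^2$. With $s=t-T(x)$, put
$$\mathbf v=\dot q-Q'_{k(x)}(s),\qquad\mathbf r_b=D_bq-\bar R_b,$$
so that $E=|\mathbf v|^2+\sum_b|\mathbf r_b|^2$.

On bounded time intervals, the velocities and strains of the modulated and unmodulated waves differ by $O((|\phi|+|p|)e^{-3a|\kappa\cdot x|})$. The same holds for their time derivatives. So, by (22), $(\mathbf v,\mathbf r)$ is $C^1$ in $\ell^2$ and has initial norm $O(\epsilon)$.

Let $[0,t_*)$ be the maximal interval on which this norm is less than $\delta/2$. There $q-u$ solves (23). Solutions of (23) that differ by $O(e^{C|x|})$ and have the same data coincide, as one sees by iterating the integral equation. Hence $q-u=\tilde q$ on $[0,t_*)$.

It follows that $\mathbf v=w'+\dot u$ and $\mathbf r_b=\rho_b+u_b$. By (14), (22) and Lemma 7,
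$$\int_0^{t_*}\sum_xe^{-2a|s|}E\,dt\lesssim\epsilon^2. \tag{24}$$

**Energy.** Equations (1) and (2) give
$$\dot{\mathbf v}=\sum_bV_b'(\mathbf r_b)+O(e^{-4a|s|}E^{1/2}),\qquad\dot{\mathbf r}_b=D_b\mathbf v+O(e^{-4a|s|}Z),$$
$$\mathbf r_{-b}(x+b)=-\mathbf r_b(x)+O(e^{-4a|s|}Z).$$
Let $\mathcal H=\frac12\sum_x\big(|\mathbf v|^2+\sum_bV_b(\mathbf r_b)\big)\asymp\sum_xE$. The principal terms of $\dot{\mathcal H}$ sum to
$$\tfrac12\sum_{x,b}\mathbf v(x)\cdot\big[V_b'(\mathbf r_b(x))+V_{-b}'(\mathbf r_{-b}(x+b))\big],$$
and the bracket is $O(e^{-4a|s|}Z)$. Thus
$$|\dot{\mathcal H}|\lesssim\sum_xe^{-4a|s|}(E+Z^2).$$
By (22) and (24), $\mathcal H\lesssim\epsilon^2$. Hence $t_*=\infty$ and (4) holds. The time integrand in (4) is integrable and Lipschitz, so it tends to zero.

Finally, let $d\ge2$, and suppose $|p(x_j)|\ge c>0$ along a sequence $|x_j|\to\infty$. Since $\nabla p\in\ell^2$, we have $p(x_j+y)-p(x_j)\to0$ for each fixed $y$. Infinitely many $y\in\mathbb Z^d$ satisfy $|\kappa\cdot y|\le\sqrt d\,|\kappa|$. This contradicts $P<\infty$. ∎

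## 5. Proof of Theorem 2

Put
$$\beta=\frac1{24}\sum_b(\kappa_b^0)^4K_b\mathbf n\cdot\mathbf n>0,\qquad\kappa=(1-4\beta h^2)^{1/2}\kappa^0,\qquad a=\hat ah.$$
Here $\hat a>0$ is a small fixed constant and $h\to0$. Let
$$S=\operatorname{sech}^2s,\qquad\Omega(\mu)=\sum_bK_b(\cosh(\mu\cdot b)-1).$$
Note that $S''=4S-6S^2$. Also $\gamma''(\kappa^0)>0$, because $\gamma(k)\ge\Gamma(k)\mathbf n\cdot\mathbf n$ with equality at $\kappa^0$.

### 5.1 Existence

We follow the method of [FP, HML, CH]. Let $\mathcal A_bv(s)=\int_{s-k_b/2}^{s+k_b/2}v$. For decaying $v=Q_k'$, equation (2) is equivalent to
$$v+\tfrac12\sum_b\mathcal A_bV_b'(-\mathcal A_bv)=0. \tag{25}$$
At $k=\kappa$, the linear part has symbol $\Theta(\lambda)=I-\lambda^{-2}\Omega(\lambda\kappa)$. It satisfies
$$\Theta(i\tau)\ge c\big(h^2+\min(\tau^2,1)\big),\qquad|\Theta'(\lambda)|\lesssim\min(|\lambda|,1)\quad(|\operatorname{Re}\lambda|\le1).$$
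For small $\hat a$, it follows that $|\Theta(\lambda)^{-1}|\lesssim(h^2+\min(|\lambda|^2,1))^{-1}$ on $|\operatorname{Re}\lambda|\le4a$. Together with Taylor expansion on bounded sets, this gives
$$h^2\Theta(h\lambda)^{-1}\to\frac{\mathbf n\otimes\mathbf n}{\beta(4-\lambda^2)}\quad\text{uniformly on }|\operatorname{Re}\lambda|\le4\hat a. \tag{26}$$

Let $\mathcal X^j$ be the space of even functions $f$ with $\cosh(4\hat as)f\in H^j$. Set $v(s)=h^2\hat v(hs)$ and invert $\Theta$. Then (25) becomes a fixed-point equation $\hat v=\Psi_h(\hat v)$ in $\mathcal X^1$. Its limit is
$$\Psi_0(\hat v)=-\frac{\mathbf n}{4\beta}(4-\partial^2)^{-1}\sum_b(\kappa_b^0)^3V_b'''(0)[\mathbf n,\hat v,\hat v],$$
which has the fixed point $\hat v_0=-24\beta g^{-1}S\,\mathbf n$.

The rescaled $\mathcal A_b$ converge to $\kappa_b^0$ in norm from $\mathcal X^1$ to $\mathcal X^0$, and the limit in (26) is smoothing. So $\Psi_h(\hat v_0)\to\hat v_0$ and $\Psi_h'(\hat v_0)\to\Psi_0'(\hat v_0)$ in norm. The second derivatives are locally uniformly bounded.

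The operator $I-\Psi_0'(\hat v_0)$ is invertible. Indeed, it is a compact perturbation of $I$, and the decaying solutions of $(4-\partial^2-12S)f=0$ are multiples of the odd function $S'$. The contraction principle now gives solutions $\hat v_h\to\hat v_0$ in $\mathcal X^1$.

Fix $h$. Since $\mathcal A_b$ gains a derivative, the rescaled solution lies in every $\mathcal X^j$. Equation (25) is $C^1$ in $(k,v)$ on each of these spaces with $j\geq1$. Its $v$-derivative is invertible on $\mathcal X^1$ and equals $I$ plus a smoothing operator, so it is invertible on each $\mathcal X^j$.

The implicit function theorem gives $v_k$ for $k$ near $\kappa$. Each further $k$-derivative of (25) costs at most one $s$-derivative, so by induction $v_k$ is smooth in $k$ in every $\mathcal X^j$. Evenness gives the normalization. This proves (W).

### 5.2 The limiting spectral problem

The limit will be the linearized KP-II problem, which is explicitly solvable (cf. [APS, M2]). Put
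$$\Pi(\lambda)=\lambda^4-4\lambda^2-z\lambda-r,\qquad\mathcal P(z,r)=\Pi(\partial)+12S\partial^2:H^4_{\hat a}\to L^2_{\hat a}.$$

**Lemma 9.** *The operator $\mathcal P(z,r)$ is invertible if $\operatorname{Re}z\ge0$, $r\ge0$ and $(z,r)\ne0$. At the origin it has index zero and a one-dimensional kernel, with dispersion function*
$$r+\tfrac3{16}z^2-\tfrac3{64}z^3+O(z^4). \tag{27}$$

*Proof.* Let $\operatorname{Re}z\ge0$ and $r\ge0$. On the line $\lambda=\hat a+i\tau$,
$$\operatorname{Re}(-\Pi(\lambda)/\lambda)\ge\hat a(4-\hat a^2+3\tau^2)>0.$$
So $\Pi(\partial)$ is invertible and $\mathcal P$ has index zero. By continuation from $z=r=0$, exactly one root $\lambda$ of $\Pi$ has real part greater than $\hat a$. The solutions of $\mathcal PY=0$ that are admissible at $-\infty$ therefore form a one-dimensional space.

For any $\lambda$, direct computation gives
$$\mathcal Pe^{\lambda s}=e^{\lambda s}\big(\Pi(\lambda)+12\lambda^2S\big),$$
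$$\mathcal P(e^{\lambda s}\tanh s)=e^{\lambda s}\big(\Pi(\lambda)\tanh s+(4\lambda^3+8\lambda-z)S\big).$$
So this space is spanned by
$$Y=e^{\lambda s}(4\lambda^3+8\lambda-z-12\lambda^2\tanh s).$$
Admissibility at $+\infty$ forces $z=4\lambda(\lambda-1)(\lambda-2)$. With $\nu=\lambda(\lambda-2)$, the equation $\Pi(\lambda)=0$ then reads $r=-3\nu^2$.

Since $r\ge0$, the number $\nu$ is imaginary. Since $\operatorname{Re}\lambda>0$, we have $\lambda=1+\sqrt{1+\nu}$. Thus
$$z=4\nu\sqrt{1+\nu},\qquad r=-3\nu^2. \tag{28}$$
For imaginary $\nu\ne0$, this gives $\operatorname{Re}z<0$. This proves the invertibility claim.

At the origin, the kernel is spanned by $1+\tanh s$, and the range annihilates $S'$. Since $\int S'(1+\tanh s)=-\int S^2\ne0$, the dispersion function has nonzero $r$-derivative. It vanishes on the curve (28) for all small complex $\nu$, because $Y\in H^4_{\hat a}$ there. Eliminating $\nu$ gives (27), up to a nonvanishing factor. ∎

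### 5.3 Convergence of symbols

Let $\Delta_bw=e^{\zeta\cdot b}w(\cdot-\kappa_b)-w$ and $W_b=V_b''(R_b)-K_b$. Since $W_b(s+\kappa_b)=W_{-b}(s)$,
$$L(\zeta)=L^0(\zeta)+\tfrac12\sum_b\Delta_{-b}W_b\Delta_b. \tag{29}$$
Here $L^0$ has symbol $\lambda^2-\Omega(\mu)$, with $\mu=\zeta-\lambda\kappa$. The operator $\Delta_{b'}(L^0)^{-1}\Delta_{-b}$ has symbol
$$G_{b'b}(\lambda)=(e^{\mu\cdot b'}-1)(e^{-\mu\cdot b}-1)(\lambda^2-\Omega(\mu))^{-1}.$$

Introduce coordinates $(z,\eta)$, and define $r$, by
$$\zeta=\tfrac12\beta h^3z\,\kappa^0+h^2\eta,\qquad\gamma'(\kappa^0)\cdot\eta=0,\qquad r=-\frac{\gamma''(\kappa^0)[\eta,\eta]}{2\beta}.$$
We work on a line $\lambda=\Lambda+i\tau$, in two regimes.

1. $\zeta=\sigma\kappa+i\theta$ with $\sigma\ge0$, $\theta\in[-\pi,\pi]^d$, and $\Lambda=a_\sigma$. Here $\operatorname{Re}z\ge0$ and $r\ge0$.
2. $(z,\eta)$ lies in a small complex ball independent of $h$, and $\Lambda=a$. In this regime, read $\sigma=0$ in the estimates.

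**Lemma 10.** *In both regimes, $L^0:H^1_\Lambda\to H^{-1}_\Lambda$ is invertible for small $h$. Let $h\to0$ along a sequence. If $|(z,\eta)|\to\infty$, then $h^2G\to0$ uniformly on the line. If $(z,\eta)$ converges, then, with $\Pi$ taken at the limit,*
$$h^2G_{b'b}(h\lambda)\to\frac{\kappa_{b'}^0\kappa_b^0}{\beta}\frac{\lambda^2}{\Pi(\lambda)}\,\mathbf n\otimes\mathbf n\quad\text{uniformly on }\operatorname{Re}\lambda=\hat a. \tag{30}$$

*Proof.* Write $\mu\cdot b=-\alpha_b+i\xi_b$ and $c_b=\sinh\alpha_b/\Lambda$. For $y\in\mathbb C^m$, put $K_b[y]=\bar y\cdot K_by$. Expanding the squares verifies the identity
$$\begin{aligned}\Lambda^{-1}\operatorname{Re}\big(\bar\lambda\,\bar y\cdot(\lambda^2-\Omega)y\big)={}&|\lambda|^2\Big(|y|^2-\tfrac12\sum_bc_b^2K_b[y]\Big)\\&+\tfrac12\sum_bK_b[y]\Big((c_b\tau+\sin\xi_b)^2+(\cosh\alpha_b-\cos\xi_b)^2\Big).\end{aligned}$$

Let $k=\kappa-\operatorname{Re}\zeta/\Lambda$. Then $\alpha_b=\Lambda k_b=O(a)$ and $c_b=k_b(1+O(a^2))$. In regime 1, $\gamma(k)=(1-\sigma/\Lambda)^2(1-4\beta h^2)$. In regime 2, $\gamma(k)\le1-3\beta h^2$ if the ball is small.

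For small $\hat a$, the first bracket is therefore at least $c(h^2+\sigma/\Lambda)|y|^2$. Also $\cosh\alpha_b-\cos\xi_b\asymp|e^{\mu\cdot b}-1|^2$. With $\varrho=\max_b|e^{\mu\cdot b}-1|$, we obtain
$$\big|(\lambda^2-\Omega)^{-1}\big|\lesssim\frac{|\lambda|}{(h^3+\sigma)|\lambda|^2+h\varrho^4+h\sum_b(c_b\tau+\sin\xi_b)^2}. \tag{31}$$
Since $\Omega$ is bounded on the line, $L^0$ is invertible.

Now consider any sequence of points at which $h^2|G|$ is bounded below. Since $|\Omega|\lesssim\varrho^2$, we must have $|\lambda|\lesssim\varrho$; otherwise $G$ would be bounded. By (31),
$$(h^3+\sigma)|\lambda|^2+h\varrho^4+h\sum_b(c_b\tau+\sin\xi_b)^2\lesssim h^2\varrho^2|\lambda| .$$
This gives in turn $\varrho\lesssim h$, $|\lambda|\asymp h$, $\sigma\lesssim h^3$ and $c_b\tau+\sin\xi_b=O(h^2)$.

In regime 1, $\xi_b=\theta\cdot b-\tau\kappa_b$ and $\theta\in[-\pi,\pi]^d$, so $\theta=O(h)$. Then $c_b\tau+\sin\xi_b=\theta\cdot b+O(h^3)$, so $\theta=O(h^2)$. In both regimes, therefore, such a sequence satisfies
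$$|\lambda|\asymp h,\qquad\zeta=O(h^2). \tag{32}$$

In the range (32),
$$\lambda^{-2}\Omega(\mu)=\Gamma(\kappa-\zeta/\lambda)+\frac{\lambda^2}{24}\sum_b\kappa_b^4K_b+O(h^3).$$
So $I-\lambda^{-2}\Omega$ has one small eigenvalue. Its projection tends to $\mathbf n\otimes\mathbf n$, and the complementary block has bounded inverse. With $\hat\lambda=\lambda/h$, this eigenvalue equals
$$\beta h^2\Big(4-\hat\lambda^2+\frac{z(1+O(h^2))}{\hat\lambda}-\frac{\gamma''(\kappa^0)[\zeta,\zeta]}{2\beta h^4\hat\lambda^2}+O(h)\Big).$$

If $|(z,\eta)|\to\infty$ within (32), then $\eta$ is bounded and $|z|\to\infty$, so $h^2G\to0$. This proves the first limit.

If $(z,\eta)$ converges, the bracket tends to $-\Pi(\hat\lambda)/\hat\lambda^2$. This proves (30) on bounded sets. Along sequences with $|\hat\lambda|\to\infty$, (32) fails, so both sides of (30) tend to zero. ∎

### 5.4 Verification of (S)

The perturbation in (29) is compact, so $L(\zeta)$ has index zero. We use the Birman–Schwinger principle: $I+\mathsf A\mathsf B$ and $I+\mathsf B\mathsf A$ have kernels of equal dimension, and
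$$(I+\mathsf A\mathsf B)^{-1}=I-\mathsf A(I+\mathsf B\mathsf A)^{-1}\mathsf B .$$
In particular, they have the same dispersion function. So we may replace $L(\zeta)$ by $\mathcal M_h=I+\frac12GW$ on $(L^2_\Lambda)^{\mathcal B}$.

Rescale $s$ by $h$. By Section 5.1,
$$h^{-2}W_b(s/h)\to24\beta g^{-1}\kappa_b^0\,S\,V_b'''(0)[\mathbf n]\quad\text{uniformly}.$$
By Lemma 10, $\mathcal M_h\to I$ in norm if $|(z,\eta)|\to\infty$. If $(z,\eta)$ converges, then $\mathcal M_h\to\mathcal M_0$ in norm, where
$$(\mathcal M_0f)_{b'}=f_{b'}+\frac{12}g\,\kappa_{b'}^0\,\mathbf n\;\partial^2\Pi(\partial)^{-1}S\sum_b(\kappa_b^0)^2V_b'''(0)[\mathbf n,\mathbf n,f_b].$$
Exchanging factors once more turns $\mathcal M_0$ into $I+12\,\Pi(\partial)^{-1}S\partial^2=\Pi(\partial)^{-1}\mathcal P$.

By Lemma 9 and norm convergence, $\dim\ker L(0)\le1$ for small $h$. Hence $\ker L(0)=\mathbb CQ'$.

Lyapunov–Schmidt reduction with fixed real complements gives dispersion functions $\mathcal D_h\to\mathcal D_0$, uniformly on a fixed complex ball in $(z,\eta)$. Each $\mathcal D_h$ vanishes to second order at $0$ by (13), whose derivation did not use dissipativity.

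In these coordinates, $\kappa$ points along the positive $z$-axis. By (27), up to a nonvanishing factor, $\mathcal D_0$ has quadratic and cubic parts
$$A=\tfrac3{16}z^2-\frac{\gamma''(\kappa^0)[\eta,\eta]}{2\beta},\qquad B=-\tfrac3{64}z^3 .$$
Since $\gamma''(\kappa^0)>0$, both conditions in (3) hold. By Lemma 3, $\mathcal D_h$ is dissipative for small $h$. It also has no zeros in regime 1 within a fixed punctured neighbourhood of $(z,\eta)=0$.

Finally, suppose the invertibility in (S) failed along a sequence $h\to0$. By the previous paragraph, the corresponding points $(z,\eta)$ stay away from zero. They cannot tend to infinity, since then $\mathcal M_h\to I$. They cannot have a finite nonzero limit point, since $\mathcal M_0$ is invertible there by Lemma 9. This contradiction proves (S), and with it Theorem 2. ∎
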